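\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\e}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bq}{\mathbf{q}}
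\newcommand{\bt}{\mathbf{t}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\inst}{\mathrm{inst}}
\newcommand{\spin}{\mathsf{s}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\res}{res}

\title{Refined mirror symmetry through the $x-y$ duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We deduce a vanishing theorem for triple Hodge integrals from the $x-y$ duality of generalized topological recursion. We use it to prove the conifold gap for the equivariant Gromov--Witten theory of $X\times\C^2$, where $X$ is a toric Calabi--Yau threefold resolving an isolated singularity and the two weights on $\C^2$ are independent. It follows that this theory is computed in all genera by the refined B-model and satisfies the blowup equations. For the threefolds that engineer pure $SU(N)$ gauge theory, we conclude that it equals Nekrasov's partition function, as conjectured by Brini and Schuler.
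\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Various kinds of refined topological strings}
Topological recursion on the mirror curve of a toric Calabi--Yau threefold $X$ computes the Gromov--Witten invariants of $X$ in all genera~\cite{BKMP,EO,FLZ}. This theory is expected to be the slice $\e_1+\e_2=0$ of a theory with two parameters, the refined topological string. The latter has several descriptions.
\begin{itemize}
\item For certain $X$ it is Nekrasov's instanton partition function~\cite{Nek,IKV}. In general it is the $K$-theoretic count of stable pairs of Nekrasov and Okounkov~\cite{NO}.
\item In the refined B-model of Krefl--Walcher~\cite{KW} and Huang--Klemm~\cite{HK}, the free energies are functions of the mirror curve. They obey the holomorphic anomaly equations and a gap condition at nodal curves.
\item The blowup equations of Nakajima and Yoshioka~\cite{NY} are conjectured to extend from gauge theory to all local Calabi--Yau threefolds~\cite{GG,HSW}.
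\item Brini and Schuler~\cite{BS} proposed a definition by maps from curves: the equivariant Gromov--Witten theory of the Calabi--Yau fivefold $X\times\C^2$, with weights $\e_1,\e_2$ on $\C^2$. They conjectured that it agrees with the first two descriptions.
\end{itemize}
For $\e_1+\e_2=0$ the comparison with gauge theory follows from the topological vertex~\cite{LLZ}. For independent weights, localization gives integrals of five Hodge classes, for which no closed formula is available.

\subsection{Towards a proof through \texorpdfstring{$x-y$}{x-y} duality}
Alexandrov, Bychkov, Dunin-Barkowski, Kazarian, and Shadrin~\cite{ABDKS} based their generalized topological recursion on the $x-y$ duality. They showed that the duality controls collisions of special points, and they asked how the recursion is related to intersection theory on moduli spaces of curves. We apply their duality to the fivefold.

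Three of the five Hodge classes can be taken with weights $\e_1$, $\e_2$, and $-\e_1-\e_2$. These weights sum to zero, so the vertices of Givental's graph sum are computed by the ordinary, unrefined recursion on a sphere with three logarithmic points. When the mirror curve acquires a node, two of these points collide at one type of vertex. The dual recursion is regular under this collision, and this gives the gap.

\subsection{Results and earlier work}
We prove three theorems, at arbitrary $\e_1,\e_2$ and in all genera.
\begin{itemize}
\item For the toric threefolds of Section~\ref{sec:threefolds}, which include all toric local del Pezzo surfaces, the refined Gromov--Witten potential is the unique solution of the refined B-model (Theorem~\ref{th:mirror}).
\item It satisfies the blowup equations (Theorem~\ref{th:blowup}).
\item For the $SU(N)$ geometries, among them local $\bP^1\times\bP^1$, it equals Nekrasov's partition function (Theorem~\ref{th:nekrasov}).
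\end{itemize}

The closest earlier work is~\cite{BS}. It proves the conjecture for the resolved conifold. For local $\bP^2$ it proves the Nekrasov--Shatashvili limit, the refined anomaly equations, and the leading behavior at the conifold point. The unrefined gap was proved by Brini for local $\bP^2$~\cite{Bri} and by Fang, Chen, Chen, and Zong for toric mirror curves~\cite{FCCZ}. To our knowledge, the refined gap and the equality with the sheaf count were not known for any $X$ with a compact divisor.

Several ideas are borrowed. The anomaly equations are treated as a Fourier transform, as in~\cite{ABK}, and derived from a change of opposite subspace, as in~\cite{CI}. That the gap should fix the holomorphic ambiguity was proposed in~\cite{HKR}. The modular nature of the blowup equations and their compatibility with the anomaly equations were observed in~\cite{HSW,Sun}. We do not use the refined topological recursion of~\cite{Osu}.

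\subsection{Organization of the paper}
Section~\ref{sec:main} contains the definitions and the statements. Section~\ref{sec:xy} proves the vanishing theorem for Hodge integrals. In Section~\ref{sec:graphs} we extend Givental's formula to all frames, and in Section~\ref{sec:gap} we prove the gap. Section~\ref{sec:blowup} derives the blowup equations. Section~\ref{sec:examples} treats local $\bP^2$ and the $SU(N)$ geometries.

\subsection{Notation}
\begin{itemize}
\item $\hbar=\e_1\e_2$ and $\e_3=-\e_1-\e_2$.
\item $\varsigma(w)=e^{w/2}-e^{-w/2}$ and $\cS(w)=\varsigma(w)/w$.
\item $[v^r]$ extracts the coefficient of $v^r$.
\item The superscripts $(1)$ and $(2)$ mean that $(\e_1,\e_2)$ is replaced by $(\e_1,\e_2-\e_1)$ and by $(\e_1-\e_2,\e_2)$, respectively.
\item Series in the equivariant parameters are formal and are graded by total degree.
\end{itemize}

\section{Refined potentials}\label{sec:main}

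\subsection{Toric threefolds}\label{sec:threefolds}
Let $\Delta\subset\R^2$ be a convex lattice polygon whose only boundary lattice points are its vertices. Assume that the set $I$ of its interior lattice points is not empty. We put one vertex at the origin and denote the set of the other vertices by $M$. Unless stated otherwise, $j\in I$ and $m,m'\in M\sqcup I$.

A unimodular triangulation of $\Delta$ defines a toric Calabi--Yau threefold $X$ with toric divisors $D_0$ and $D_m$. The divisors $D_j$ are compact. \emph{We assume that $-\sum_j\rho_jD_j$ is ample for some $\rho_j>0$.} Every $\Delta$ has such a triangulation: use generic values of a function that is strictly concave inside $\Delta$ and vanishes on the boundary.

The equivariant parameters $u=(u_1,u_2)$ and $\e_3$ are defined by $\sum_m mD_m=u$ and $D_0+\sum_mD_m=\e_3$. For $\beta\ne0$, the refined invariants of~\cite{BS} are
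\begin{equation}
N_{g,\beta}=\int_{[\oM_g(X\times\C^2,\beta)]^{\rm vir}}1
=\frac1\hbar\int_{[\oM_g(X,\beta)]^{\rm vir}}\prod_{i=1}^2\bigl(\e_i^g-\lambda_1\e_i^{g-1}+\dots+(-1)^g\lambda_g\bigr).
\end{equation}
The space $\oM_g(X,\beta)$ is proper. Hence $\hbar N_{g,\beta}$ is a homogeneous polynomial of degree $2g$ in $\e_1,\e_2,u$.

Put $\bt=\sum t_mD_m$, $Q^\beta=e^{\bt\cdot\beta}$, and $\tilde t_m=t_m-\pi\ii\, m_1m_2$. Let $\mathcal C(t)$ be the sum of those monomials of $\frac16\int_X\bt^3$ that contain some $t_j$. Let $\chi_j$ and $K_j$ be the Euler characteristic and the canonical class of $D_j$.

\begin{definition}
The \emph{refined potential} of $X$ is
\begin{equation}\label{eq:F}
F=F^{\cl}+\sum_{g\ge0,\ \beta\ne0}N_{g,\beta}Q^\beta,\qquad
F^{\cl}=\frac{\mathcal C(\tilde t)}{\hbar}+\sum_j\Bigl(\frac{K_j^2-\chi_j}{24}+\frac{\e_3^2\chi_j}{24\hbar}\Bigr)t_j .
\end{equation}
We write $F_g$ for its part of degree $2g-2$, and we put $\cF=\hbar F_0$ and $Z=e^F$.
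\end{definition}

The term $F^{\cl}$ is the contribution of constant maps, up to terms that depend only on $t_M=(t_m)_{m\in M}$ and up to the shift $t\to\tilde t$. Its linear part comes from $-\frac1{24}\int_{X\times\C^2}\bt\,c_4$.

\subsection{Mirror curves and frames}\label{sec:frames}
The mirror curve $\Sigma_c\subset(\C^*)^2$ is the zero set of
\[
H=1+\sum_mc_me^{m\cdot\theta},\qquad \theta=(\theta_1,\theta_2).
\]
Let $\cB=\C^I\times\C^M$ be the space with coordinates $c_j$, $j\in I$, and $t_m=\log c_m$, $m\in M$. Let $\cD\subset\cB$ be the hypersurface of singular curves. Over a generic point of $\cD$ the curve has exactly one node~\cite{GKZ}. Put $\Omega=d\theta_1/\partial_{\theta_2}H$. The period of a cycle $\gamma\in H_1(\Sigma_c,\Z)$ is defined, up to a constant, by
\[
d\Pi_\gamma=\frac1{2\pi\ii}\sum_mdc_m\oint_\gamma e^{m\cdot\theta}\Omega .
\]

In the \emph{large radius region}, where all $Q^\beta$ are small, $\Sigma_c$ is glued from pairs of pants. There is one neck for each edge of the triangulation. Let $A_m$ be the sum of the neck cycles along a path of edges from $0$ to $m$. When all $(-1)^{m_1m_2}c_m$ are positive, the curve has a real oval $B_j$ for each $j\in I$. The cycles $A_m,B_j$ form a basis of $H_1(\Sigma_c,\Z)$, and the $A_m$ with $m\in M$ span the kernel of the intersection form. The genus zero mirror theorem~\cite{Giv98,CKYZ,FLZ} states that, for suitable orientations and constants,
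\begin{equation}\label{eq:genus0}
\Pi_{A_m}=t_m,\qquad 2\pi\ii\,\Pi_{B_j}=\partial_j\cF,\qquad\text{where }\partial_m=\partial/\partial t_m .
\end{equation}
The shift $t\to\tilde t$ removes a linear term from the second formula. Indeed, up to a constant, both of its sides are asymptotic to the area $\frac12\int_{D_j}\tilde\bt^2$ of the tropical polygon that approximates the oval.

\begin{definition}
A \emph{frame} at $c\notin\cD$ is a basis $A_m,B_j$ of $H_1(\Sigma_c,\Z)$ with the same intersection numbers as above and the same $A_m$ for $m\in M$. Its periods $t_m=\Pi_{A_m}$ are local coordinates on $\cB$.
\end{definition}

Any two frames at $c$ are related by a sequence of the following \emph{moves}, which we let act on $Z$. Here $t_I=(t_j)_{j\in I}$ and all matrices are integral.
\begin{itemize}
\item[(a)] $t_I'=Lt_I+L't_M+\mathrm{const}$ with $\det L=\pm1$, and $Z'(t')=Z(t)$.
\item[(b)] $t'=t$ and $Z'=\exp\bigl(\frac{\pi\ii}{\hbar}(t_I\cdot Et_I+2t_I\cdot E't_M)\bigr)Z$, with $E$ symmetric.
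\item[(c)] $t'_j=\partial_j\cF/2\pi\ii$ and $Z'(t')=\int e^{-2\pi\ii\,t_I\cdot t_I'/\hbar}Z(t)\,dt_I$.
\end{itemize}
The integral in (c) is the formal stationary phase expansion, normalized by $(2\pi\hbar)^{-|I|/2}$. The moves preserve~\eqref{eq:genus0} up to constants. The matrix $\operatorname{Re}\partial_i\partial_j\cF$, $i,j\in I$, is positive definite in every frame: it is definite by Riemann's relations, and its sign can be read off at large radius.

The form $e^{j\cdot\theta}\Omega$ has a nonzero residue at a node. Hence, near a generic point $c^0\in\cD$, the vanishing cycle is non-separating and can be taken as one of the cycles $A_j$, say $A_1$. We normalize $a=t_1$ to vanish on $\cD$ and call this a \emph{conifold frame}. Its periods $t_m$ are holomorphic coordinates at $c^0$.

\subsection{Main statements}
Let
\begin{equation}
\Upsilon(a)=\frac{1}{\varsigma(\e_1\partial_a)\,\varsigma(\e_2\partial_a)}\log a
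=\frac{a^2}{2\hbar}\Bigl(\log a-\frac32\Bigr)-\frac{\e_1^2+\e_2^2}{24\hbar}\log a+\dotsb
\end{equation}
be the asymptotic series of the logarithm of the double gamma function.

\begin{theorem}[Refined mirror symmetry]\label{th:mirror}\leavevmode
\begin{enumerate}
\item Each $F_g$ converges at large radius and continues analytically along every path in $\cB\setminus\cD$. Continuation and moves give a potential in every frame. For $g\ge1$, its derivatives $\partial_jF_g$ depend only on the frame, and not on the path or the moves.
\item In a conifold frame, every homogeneous part of $F+\Upsilon(a)$ is holomorphic at the generic points of $\cD$.
\item There is only one series of the form~\eqref{eq:F} with given $F_0$ and $F^{\cl}$ that has properties \textup{(1)} and \textup{(2)}. In particular, $N_{g,\beta}$ does not depend on $u$.
\end{enumerate}
\end{theorem}

Property (1) is the integrated form of the refined holomorphic anomaly equations~\cite{ABK}. Property (2) is the refined gap condition of~\cite{KW,HK}.

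Next, fix $r\in\R^M$ with $r_m\in\frac12m_1m_2+\Z$. In the large radius frame put
\begin{equation}\label{eq:Zhat}
\hat Z_r(t)=\sum_n\sgn(n)\,Z^{(1)}(t+\e_1n)\,Z^{(2)}(t+\e_2n),\qquad \sgn(n)=e^{\pi\ii\sum_jn_j}.
\end{equation}
The sum is over the vectors $n$ with $n_m=r_m$ for $m\in M$ and $n_j\in\frac12j_1j_2+\Z$ for $j\in I$. Put $\mathbf n=\sum n_mD_m$ and
\begin{equation}
f_j(n)=\frac{K_j^2-2\chi_j}{24}-\frac12\int_{D_j}\mathbf n^2 .
\end{equation}

\begin{theorem}[Blowup equations]\label{th:blowup}
Assume that $\sum_j\rho_jf_j(n)<0$ for every $n$ in~\eqref{eq:Zhat} with $f(n)\ne0$. Then $\hat Z_r=\kappa_rZ$, where
\[
\kappa_r=\sum_{n:\,f(n)=0}\sgn(n)\exp\bigl(F^{\cl,(1)}(t+\e_1n)+F^{\cl,(2)}(t+\e_2n)-F^{\cl}(t)\bigr)
\]
depends only on $t_M,\e_1,\e_2$.
\end{theorem}

Finally, let $N\ge2$. Let $X_N$ correspond to the polygon with vertices $(0,0)$, $(0,1)$, $(N,0)$, $(N,-1)$ and the triangulation that contains the horizontal diagonal. Thus $X_2$ is local $\bP^1\times\bP^1$. Write $t_0=0,t_1,\dots,t_N$ for the variables on the diagonal and $t_\pm$ for the other two. Put
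\[
a_i=t_i-t_{i-1}-t_N/N\quad(1\le i\le N),\qquad \fq=e^{t_++t_--t_N}.
\]
Nekrasov's function is the sum over $N$-tuples of partitions
\begin{equation}
Z^{\inst}(\ba,\fq)=\sum_{Y_1,\dots,Y_N}\fq^{\sum|Y_i|}\prod_{i,j=1}^N\prod_{s\in Y_i}\frac1{\varsigma(E_{ij}(s))\,\varsigma(\e_1+\e_2-E_{ij}(s))},
\end{equation}
where $E_{ij}(s)=a_j-a_i-\operatorname{leg}_{Y_j}(s)\e_1+(\operatorname{arm}_{Y_i}(s)+1)\e_2$.

\begin{theorem}\label{th:nekrasov}
For $X=X_N$ we have
\begin{equation}\label{eq:nekrasov}
\sum_{g\ge0,\ \beta\ne0}N_{g,\beta}Q^\beta=\log Z^{\inst}(\ba,\fq)-\sum_{1\le i<j\le N}\sum_{d\ge1}\frac{e^{d\e_3/2}+e^{-d\e_3/2}}{d\,\varsigma(d\e_1)\varsigma(d\e_2)}\,e^{-d(a_i-a_j)},
\end{equation}
where the right hand side is expanded in $\fq$ and the $e^{a_{i+1}-a_i}$.
\end{theorem}

The right hand side is the logarithm of the refined vertex amplitude of $X_N$~\cite{IKV,Tak}, which computes the $K$-theoretic stable pair invariants~\cite{NO}. So Theorem~\ref{th:nekrasov} is the conjecture of~\cite{BS} for these threefolds. It also shows that Nekrasov's function has the properties listed in Theorem~\ref{th:mirror}.

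\section{\texorpdfstring{$x-y$}{x-y} duality and triple Hodge integrals}\label{sec:xy}

\subsection{Vertex integrals}
Let $\Lambda=\prod_{i=1}^3(1-\lambda_1/\e_i+\lambda_2/\e_i^2-\dotsb)$. Let $\bq(z)=q_1z+q_2z^2+\dotsb$ be a series with $q_1\ne0$. For $2g-2+n>0$ and power series $f_i(z)$, put
\[
\langle f_1,\dots,f_n\rangle_g^{\bq}=q_1^{2-2g-n}\sum_{l\ge0}\frac1{l!}\int_{\oM_{g,n+l}}\Lambda\prod_{i=1}^nf_i(\psi_i)\prod_{i=n+1}^{n+l}\Bigl(\psi_i-\frac{\bq(\psi_i)}{q_1}\Bigr).
\]
The sum is finite, and it is homogeneous of degree $2-2g-n$ in $\bq$. By the dilaton equation, differentiating with respect to $\bq$ in the direction $f\in z\C[[z]]$ amounts to inserting $-f$. The dilaton and string equations also give
\begin{equation}\label{eq:string}
\begin{aligned}
\langle \bq,f_1,\dots,f_n\rangle^\bq_g&=(2g-2+n)\langle f_1,\dots,f_n\rangle^\bq_g,\\
\langle \bq/z,f_1,\dots,f_n\rangle^\bq_g&=\textstyle\sum_i\langle f_1,\dots,(f_i-f_i(0))/z,\dots,f_n\rangle^\bq_g .
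\end{aligned}
\end{equation}
Define $e_k(z)$ and the constant $C$ by
\[
e_k(z)=\frac1{1-kz/\e_3},\qquad C^2=-\frac1{\hbar\e_3^3}.
\]
We omit the superscript $\bq$ when $\bq=ze_1(z)$.

\begin{proposition}\label{prop:vertex}
Let $n\ge1$ and $k_1,\dots,k_n\ge1$.
\begin{enumerate}
\item $\langle e_{k_1},\dots,e_{k_n}\rangle_g=0$ if $\sum k_i<2g-2+n$.
\item $\langle 1,e_{k_1},\dots,e_{k_n}\rangle_g=0$ if $\sum k_i<2g-1+n$.
\item For $g\ge1$, the expression $\e_3C^{2-2g}a^{1-2g}\langle1\rangle_g$ is the part of degree $2g-2$ of $-\partial_a\Upsilon(a)$.
\end{enumerate}
\end{proposition}

\subsection{Two formulas for one spectral curve}
Consider $\bP^1$ with a coordinate $\zeta$, the standard bi-differential, and
\[
x=-\e_1\log(\zeta-p_1)-\e_2\log(\zeta-p_2),\qquad y=\zeta,\qquad a=p_1-p_2 .
\]
The form $dx$ has a single zero $p_*$. It satisfies
\[
p_*-p_1=\e_1a/\e_3,\qquad p_*-p_2=-\e_2a/\e_3,\qquad x''(p_*)^{-1}=(\hbar Ca)^2 .
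\]
In the terminology of~\cite{ABDKS}, we declare $p_*$ to be a key point and $p_1,p_2$ to be $\vee$-key points. The point $\infty$ is non-special. The resulting differentials $\omega^{(g)}_n$ are those of the original topological recursion.

The first formula is Eynard's~\cite{Eyn,DOSS}. With $\xi=1/(\zeta-p_*)$ it reads
\begin{equation}\label{eq:eynard}
\omega^{(g)}_n=(\hbar Ca)^{2-2g}\sum_{d_1,\dots,d_n\ge0}\langle z^{d_1},\dots,z^{d_n}\rangle_g\prod_{i=1}^nd\,(-\partial_x)^{d_i}\xi(\zeta_i).
\end{equation}
To obtain this form, note that the two Laplace transforms $\int e^{-x/z}d\xi$ and $\int e^{-x/z}dy$ in Eynard's formula are beta functions, with arguments $(\e_1/z,\e_2/z)$ and $(1+\e_1/z,1+\e_2/z)$. By Mumford's formula, the normalized Stirling series of the first one is the $R$-matrix of $\Lambda$. That of the second one is $e_1(z)$ times the first.

The second formula is the $x-y$ duality~\cite[Theorem~3.6 and Section~7.2]{ABDKS}; in this form it goes back to~\cite{Hock,LogTR}. Let
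\[
\hat x=-\sum_{i=1}^2\frac{\e_i}{\cS(\hbar\partial_\zeta/\e_i)}\log(\zeta-p_i).
\]
The stable dual differentials vanish for $n\ge2$, and for $n=1$ they sum to $\hbar^{-1}(\hat x-x)d\zeta$. The duality gives the series $\omega_n=\sum_{(g,n)\ne(0,1)}\hbar^{2g-2+n}\omega^{(g)}_n$ as
\begin{equation}\label{eq:xy}
\omega_n=-\Bigl(\prod_{i=1}^n\sum_{r\ge0}\bigl(-d_i\tfrac1{dx_i}\bigr)^r[v_i^r]\Bigr)
\sum_\sigma\prod_{i=1}^n\frac{e^{v_i(\cS(v_i\hbar\partial_{\zeta_i})\hat x_i-x_i)}\,d\zeta_i}{\zeta_i-\zeta_{\sigma(i)}+\hbar(v_i+v_{\sigma(i)})/2}.
\end{equation}
Here $\sigma$ runs over the $n$-cycles, and $d\frac1{dx}$ sends a form $\omega$ to $d(\omega/dx)$. The identity holds for a formal genus parameter $\hbar$, and we specialize it to $\e_1\e_2$.

\subsection{Proof of Proposition~\ref{prop:vertex}}
We may assume that $\e_1/\e_2$ is generic.

(1) Put $p_2=0$, so that $p_1=a$. The function $\mathsf X=e^{-x/\e_3}=\zeta^{-1}+\dotsb$ is a local coordinate at $\infty$ that depends holomorphically on $a$. Lagrange inversion gives
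\[
\xi=\sum_{k\ge1}b_ka^{k-1}\mathsf X^k,\qquad b_k=\binom{k\e_1/\e_3+k-1}{k-1}\ne0 .
\]
We have $-\partial_x\mathsf X^k=(k/\e_3)\mathsf X^k$. By~\eqref{eq:eynard}, the coefficient of $\prod d\mathsf X_i^{k_i}$ in $\omega^{(g)}_n$ is therefore
\[
(\hbar C)^{2-2g}\,b_{k_1}\dotsm b_{k_n}\;a^{\sum k_i-(2g-2+n)}\,\langle e_{k_1},\dots,e_{k_n}\rangle_g .
\]
On the other hand, \eqref{eq:xy} expresses $\omega^{(g)}_n$ as a polynomial in $1/x'(\zeta_i)$, $1/(\zeta_i-\zeta_l)$, and the derivatives of the functions $\log(\zeta_i-p_1)$ and $\log(\zeta_i-p_2)$. When the $\zeta_i$ lie on distinct large circles, all these are holomorphic at $a=0$. Hence no negative power of $a$ occurs.

(2) If $(g,n)$ is unstable, the hypothesis never holds. Otherwise use~\eqref{eq:string} together with $1=e_1-ze_1/\e_3$ and $(e_k-1)/z=ke_k/\e_3$. This gives
\[
\langle1,e_{k_1},\dots,e_{k_n}\rangle_g=\frac{\sum k_i-(2g-2+n)}{\e_3}\,\langle e_{k_1},\dots,e_{k_n}\rangle_g ,
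\]
and the claim follows from (1).

(3) Let $\Psi$ be the sum over $g\ge1$ of the expressions in question. The functions $\partial_x^d\xi$ with $d\ge1$ vanish at $p_1$ and $p_2$, and $\xi(p_1)-\xi(p_2)=\e_3^2/(\hbar a)$. So~\eqref{eq:eynard} gives $\int_{p_2}^{p_1}\omega_1=\e_3\Psi$.

Now compute the same integral from~\eqref{eq:xy}. Let $G$ be the rational primitive of $\hat x-x$ that vanishes at $\infty$. Then $\omega_1=dh$, where $h$ is rational in each degree and regular at $p_1,p_2$. Modulo differentials of rational functions, only the terms $r=0,1$ contribute to $h\,dx$, and
\[
h\,dx\equiv\hbar^{-1}\bigl(\tfrac12(\hat x-x)^2-Gx'\bigr)d\zeta .
\]
Let $\varrho$ be the residue of the right hand side at $p_1$. Its residue at $p_2$ is $-\varrho$. Since $\res_{p_i}h\,dx=-\e_ih(p_i)$, we get $h(p_1)-h(p_2)=\e_3\varrho/\hbar$. Hence $\Psi=\varrho/\hbar$.

It remains to compute $\varrho$. Put $\partial=\partial_\zeta$, and let $P_i=\cS(\hbar\partial/\e_i)^{-1}-1$, an even series in $\partial$ without constant term. Put $\ell_i=\log(\zeta-p_i)$. Only products of a function singular at $p_1$ with a function singular at $p_2$ contribute, so
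\[
\varrho=\res_{p_1}\Bigl(P_1\ell_1\cdot P_2\ell_2-\frac{\partial^{-1}P_2\ell_2}{\zeta-p_1}-\frac{\partial^{-1}P_1\ell_1}{\zeta-p_2}\Bigr)d\zeta .
\]
For $\phi$ regular at $p_1$ we have $\res_{p_1}(P_1\ell_1)\phi\,d\zeta=-(\partial^{-1}P_1\phi)(p_1)$. Integrating the last term by parts, we find that $\varrho$ is the value of $-\partial^{-1}(P_1P_2+P_2+P_1)\ell_2$ at $p_1$. Therefore
\[
\Psi=-\frac1\hbar\,\partial_a^{-1}\Bigl(\frac1{\cS(\e_1\partial_a)\cS(\e_2\partial_a)}-1\Bigr)\log a .
\]
This is the part of $-\partial_a\Upsilon$ of non-negative degree. \qed

\begin{example}
Direct integration over $\oM_{1,1}$ gives $\langle1\rangle_1=-\frac1{24}\bigl(\frac1{\e_1}+\frac1{\e_2}+\frac2{\e_3}\bigr)$. Hence $\e_3\langle1\rangle_1=(\e_1^2+\e_2^2)/(24\hbar)$, in agreement with (3).
\end{example}

\section{Graph sums and the anomaly equations}\label{sec:graphs}

\subsection{Recollection}
Let $\mu=2|I|+|M|-1$ be the normalized area of $\Delta$, and put
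\[
W=\e_3\log H-u\cdot\theta .
\]
Fix $c$ and take generic $(u,\e_3)$. By~\cite{Huh}, $W$ has $-\chi(\Sigma_c)$ critical points, all non-degenerate. This number is $\mu$ for a smooth curve and $\mu-1$ for a curve with one node. We label the critical points by $\alpha$ and denote the critical values by $W_\alpha$.

For a differential operator $P$ on $\cB$, define $R^\alpha_P(z)$ by the stationary phase expansion at the point $\alpha$:
\[
P\int_\alpha e^{-W/z}d\theta_1d\theta_2\ \sim\ 2\pi z\sqrt{\hbar\e_3}\;e^{-W_\alpha/z}R^\alpha_P(z).
\]
Given a frame, let $R_\varnothing$, $R_m$, $R_{mm'}\in\C^\mu[[z]]$ be the vectors that correspond to the operators $1$, $-z\partial_m$, $z^2\partial_m\partial_{m'}$. Let $\cH$ be their span over $\C$. Put
\[
\eta(R,\tilde R)=\sum_\alpha R^\alpha(z)\tilde R^\alpha(-z).
\]

\begin{definition}
A frame, with its potential, is \emph{good} if the following hold.
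\begin{itemize}
\item[(G1)] Evaluation at $z=0$ is an isomorphism $\cH\to\C^\mu$, and $\eta$ takes values independent of $z$ on $\cH$.
\item[(G2)] The pairings among $R_\varnothing$ and the $R_m$ equal the pairings of $1$ and the $D_m$ under $\hbar^{-1}\int_X$. Moreover, $\hbar\,\eta(R_j,R_{mm'})=\partial_j\partial_m\partial_{m'}\cF$ for $j\in I$.
\item[(G3)] For $n\ge1$ and $2g-2+n>0$, the derivative $\partial_{j_1}\dotsm\partial_{j_n}F_g$ is the following sum over connected stable graphs of genus $g$ with $n$ legs. Each vertex is colored by a critical point, and each graph is weighted by the inverse order of its automorphism group. A vertex of genus $h$ and color $\alpha$ carries $\langle\dotsb\rangle_h^{\bq}$ with $\bq=zR^\alpha_\varnothing(z)$. The $i$-th leg inserts $R^\alpha_{j_i}(z)$. An edge inserts
\begin{equation}\label{eq:edge}
V^{\alpha\alpha'}(z,w)=\frac{\delta^{\alpha\alpha'}-\sum_s\Phi_s^\alpha(z)\,\Phi^{s,\alpha'}(w)}{z+w},
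\end{equation}
where $\{\Phi_s\}$ and $\{\Phi^s\}$ are $\eta$-dual bases of $\cH$.
\end{itemize}
\end{definition}

By (G1), the numerator in~\eqref{eq:edge} vanishes at $w=-z$. The pairings of $D_j$ with $1$ and with every $D_m$ vanish, because $D_j$ is compact. The span of $1$ and the $D_m$ has dimension $\mu-|I|$, so it is the orthogonal complement of the span of the $D_j$. Consequently, the Gram matrix of $1$ and the $D_m$ has rank $\mu-2|I|$.

\begin{theorem}[\cite{Giv98,Giv01}, see also~\cite{CCIT}]\label{th:givental}
For generic equivariant parameters, the large radius frame is good. In this frame the formula in \textup{(G3)} holds also for legs with indices in $M$, up to additive constants, and the graph sums are holomorphic at $Q=0$.
\end{theorem}

This is the mirror theorem together with Givental's formula, applied to the toric fivefold $X\times\C^2$. Its superpotential is
\[
w_3H-u\cdot\theta+w_1+w_2-\sum_{i=1}^3\e_i\log w_i .
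\]
The integrals over $w_1$, $w_2$, and $w_3H$ split off as three gamma functions. By Mumford's formula, their Stirling series produce the class $\Lambda$ at the vertices. The vectors $R_\varnothing$, $R_m$, $R_{mm'}$ correspond to $1$, $D_m$, and the quantum product $D_m\star D_{m'}$.

\subsection{Continuation and change of frame}

\begin{proposition}\label{prop:good}
Each $F_g$ continues analytically along every path in $\cB\setminus\cD$. For generic equivariant parameters, every frame obtained by continuation and moves is good.
\end{proposition}

\begin{proof}
Let $\Sigma_c$ be smooth, and let $w=\e_3/H$. The values of the generators of $\cH$ at $z=0$, divided by $R^\alpha_\varnothing(0)$, span the polynomials of degree at most $2$ in the functions $we^{m\cdot\theta}$, restricted to the critical set. These polynomials give all functions on the critical set. Indeed, the semigroup ring of the cone over $\Delta$ is generated in degree one, and its quotient by $wH$, $w\partial_{\theta_1}H$, $w\partial_{\theta_2}H$ vanishes in degrees greater than $2$~\cite{Bat}.

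So, near any point of a path, we can choose $\mu$ generators whose values at $z=0$ form a basis. The remaining assertions of (G1) and (G2) are analytic identities, and they persist under continuation. Hence the graph sums are holomorphic along the path. This holds for equivariant parameters that are generic at each point of the path. Since $\hbar F_g$ is a polynomial of degree $2g$ in the parameters, finitely many such values determine its coefficients. Thus $F_g$ continues along the path, and the continued frame is good.

Moves (a) and (b) change the coordinates affinely and do not change $\cH$, so they preserve goodness. For move (c), let $S$ be the inverse of the matrix $(\partial_i\partial_j\cF)_{i,j\in I}$. The second derivatives in the new coordinates span the same space as the operators
\[
\partial_m\partial_{m'}-\sum_{i,j\in I}S^{ij}(\partial_j\partial_m\partial_{m'}\cF)\,\partial_i .
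\]
By (G2), this means that
\[
\cH'=(1+z\mathsf N)\cH,\qquad \mathsf N(R)=\hbar\sum_{i,j\in I}S^{ij}\eta(R_j,R)R_i .
\]
The operator $\mathsf N$ is self-adjoint and kills $R_\varnothing$ and all $R_m$. In particular, $\mathsf N^2=0$. Hence $1+z\mathsf N$ preserves $\eta$ and the values at $z=0$, which proves (G1). Property (G2) follows because the third derivatives of $\cF$ transform as a tensor under a Legendre transform.

Finally, \eqref{eq:edge} gives
\[
V'^{\alpha\alpha'}=V^{\alpha\alpha'}-\hbar\sum_{i,j\in I}S^{ij}R_i^\alpha(z)R_j^{\alpha'}(w).
\]
Substitute this in the graph sum, and cut each graph along the edges that carry the second term. By (G3) for the old frame, the result is the sum over stable Feynman graphs with propagator $-\hbar S$ and vertices $\partial_{j_1}\dotsm\partial_{j_l}F_h$. This is the stationary phase expansion of the derivatives of $\log Z'$ in move (c). So (G3) holds in the new frame.
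\end{proof}

The graph sums depend only on the frame. This proves part (1) of Theorem~\ref{th:mirror}.

\section{The conifold gap}\label{sec:gap}

Fix a generic point $c^0\in\cD$ and a conifold frame. By polynomiality, we may assume that the equivariant parameters are generic. Then $\mu-1$ critical points stay away from the curve as $c\to c^0$, and their components $R_P^\alpha$ are holomorphic at $c^0$. We label the remaining critical point by $0$.

All quantities below are meromorphic at $c^0$. To find their polar parts we work over the $a$-adic completion $\cO$ of the local ring at $c^0$.

\subsection{The critical point near the node}
We have $W=\e_3\log\tilde H$ with $\tilde H=He^{-u\cdot\theta/\e_3}$. Near the node, the Morse lemma gives coordinates in which $\tilde H=\tilde a-\xi_1\xi_2$, where $\tilde a$ is holomorphic in $c$. Expand $d\theta_1d\theta_2/d\xi_1d\xi_2$ in $\xi_1,\xi_2$, and write its part that depends only on $\xi_1\xi_2$ as $\sum_{k\ge1}\varpi_k\tilde H^{k-1}$. The $\varpi_k$ are holomorphic, and $\varpi_1(c^0)\ne0$.

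Integrating $d\theta_1d\theta_2$ over the vanishing disc, with a suitable orientation, gives
\begin{equation}\label{eq:a}
a=\sum_{k\ge1}\varpi_k\tilde a^k/k .
\end{equation}
In particular, $a/\tilde a$ is a unit. Likewise, the oscillatory integral at the point $0$ reduces to $\pm2\pi\ii\int_0^{\tilde a}\tau^{-\e_3/z}\sum_k\varpi_k\tau^{k-1}d\tau$. Therefore, for one of the two choices of $C$,
\begin{equation}\label{eq:R0}
e^{-W_0/z}=\tilde a^{-\e_3/z},\qquad R^0_\varnothing=C\sum_{k\ge1}\varpi_k\tilde a^ke_k(z).
\end{equation}
Let $\cE$ be the space of series $\sum_{k\ge1}h_k\tilde a^ke_k(z)$ with $h_k\in\cO$.

\begin{lemma}\label{lem:R0}
We have
\[
R^0_\varnothing\in\cE,\qquad R^0_m\in C\e_3\delta_{m1}+\cE,\qquad R^0_{mm'}\in\frac{C\e_3^2}{a}\,\delta_{m1}\delta_{m'1}+\cO+\cE .
\]
\end{lemma}

\begin{proof}
Since $ze_k=\e_3(e_k-1)/k$, every holomorphic vector field $\partial$ satisfies
\[
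\tilde a^{\e_3/z}(-z\partial)\,\tilde a^{-\e_3/z}\sum_kh_k\tilde a^ke_k=\e_3\,\partial\Bigl(\sum_k\frac{h_k\tilde a^k}k\Bigr)-\e_3\sum_k\frac{\partial h_k}k\,\tilde a^ke_k .
\]
Apply this to~\eqref{eq:R0}. By~\eqref{eq:a}, the first term is $C\e_3\partial_ma=C\e_3\delta_{m1}$, a constant. Apply the identity once more to the part in $\cE$. On the constant, the operator acts as multiplication by $\e_3\partial_{m'}\log\tilde a\in\e_3\delta_{m'1}/a+\cO$.
\end{proof}

Evaluate (G2) at $z=0$ and use the lemma. We find that $\partial_j\partial_m\partial_{m'}\cF+\delta_{j1}\delta_{m1}\delta_{m'1}/a$ is holomorphic. This is the gap in genus zero.

\subsection{The edges}

\begin{lemma}\label{lem:basis}
The space $\cH$ has $\eta$-dual bases whose $0$-components lie in $\cO+\cE$ and whose other components are holomorphic at $c^0$.
\end{lemma}

\begin{proof}
Consider the matrix $(\partial_j\partial_m\partial_{m'}\cF)$ with rows $j\in I\setminus\{1\}$ and columns $(m,m')\ne(1,1)$. We claim that it has rank $|I|-1$ at a generic point of $\cD$. There is nothing to prove if $|I|=1$.

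Suppose that the claim fails. Then some open subset of $\cD$ carries a nonzero vector field $\sum_{j\ne1}s_j\partial_j$ that kills $\partial_j\partial_m\cF$ for all $j\ne1$ and $m\ne1$. On $\cD$, these functions give the period matrix of the normalization of $\Sigma_c$ and the Abel--Jacobi images of the differences of its punctures. By Torelli's theorem, the normalization with its punctures is constant along an integral curve of the field. The functions $e^{\theta_1},e^{\theta_2}$ have fixed divisors, so they are constant up to scalar factors. These factors are fixed as well, because $t_M$ is constant. Hence $c$ is constant along the integral curve, a contradiction.

Now take the following $\mu$ vectors:
\begin{itemize}
\item the $R_j$, $j\in I$;
\item $\mu-2|I|$ vectors among $R_\varnothing$ and the $R_m$, $m\in M$, with invertible Gram matrix;
\item $aR_{11}$, and $|I|-1$ vectors $R_{mm'}$ that correspond to a nonzero maximal minor of the matrix above.
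\end{itemize}
By Lemma~\ref{lem:R0}, they have the required form, and their Gram matrix is holomorphic. The first group is orthogonal to the first two groups. At $c^0$ its pairing with the third group is invertible, since $\hbar\,\eta(R_j,aR_{11})=-\delta_{j1}$ there. So the Gram matrix is invertible at $c^0$, and the dual basis has the required form too.
\end{proof}

\begin{lemma}\label{lem:edges}
If $\alpha,\alpha'\ne0$, then $V^{\alpha\alpha'}$ is holomorphic at $c^0$. If $\alpha\ne0$, then the coefficients of $V^{0\alpha}(z,w)$ in $w$ lie in $\cE$. Finally,
\[
V^{00}=\sum_{k,l\ge1}v_{kl}\,\tilde a^{k+l}e_k(z)e_l(w),\qquad v_{kl}\in\cO .
\]
\end{lemma}

\begin{proof}
Use the bases of Lemma~\ref{lem:basis} in~\eqref{eq:edge}. The first assertion is immediate.

The numerator of $V^{0\alpha}$ has the form $n_0(w)+\sum_{k\ge1}n_k(w)\tilde a^ke_k(z)$, and it vanishes at $z=-w$. The second assertion now follows from
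\[
\frac{e_k(z)-e_k(-w)}{z+w}=\frac k{\e_3}\,e_k(z)e_k(-w).
\]

The numerator of $V^{00}$ has the form $\sum_{k,l\ge0}n_{kl}\tilde a^{k+l}e_k(z)e_l(w)$, where $e_0=1$. Modulo any power of $a$, it is a rational function that vanishes on the line $z+w=0$. Its quotient by $z+w$ has only simple poles, at $z=\e_3/k$ and $w=\e_3/l$, and vanishes at infinity in each variable. Comparing the residues gives the stated form, with $v_{kl}=kl\,n_{kl}/(\e_3(k+l))$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:mirror}(2)}
Let $g\ge1$, and compute $\partial_jF_g$ by (G3). Only the vertices of color $0$ can produce a pole. We have $ze_k=\frac1kze_1+\frac{\e_3}k(e_k-e_1)$. By~\eqref{eq:a} and~\eqref{eq:R0}, the series $\bq$ at these vertices is
\[
zR^0_\varnothing=Ca\,ze_1+\delta\bq,\qquad
\delta\bq=C\e_3\sum_{k\ge2}\frac{\varpi_k\tilde a^k}{k}(e_k-e_1)\in\cE .
\]
Since $\delta\bq/a=O(a)$ and $\delta\bq(0)=0$, we may expand each vertex in $\delta\bq$. This produces additional insertions from $\cE$. By Lemmas~\ref{lem:R0} and~\ref{lem:edges}, all other insertions at such a vertex are in $\cE$ as well, with one exception: the constant $C\e_3\delta_{j1}$ on the leg.

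Thus every vertex of color $0$ and genus $h$ is an $\cO$-linear combination of the expressions
\[
a^{2-2h-n}\,\tilde a^{\sum k_i}\langle e_{k_1},\dots,e_{k_n}\rangle_h,\qquad
a^{1-2h-n}\,\tilde a^{\sum k_i}\langle1,e_{k_1},\dots,e_{k_n}\rangle_h .
\]
For $n\ge1$ these are regular, by parts (1) and (2) of Proposition~\ref{prop:vertex}. The case $n=0$ occurs only for the graph with one vertex and no edges. Its contribution is $\delta_{j1}\,\e_3C^{2-2g}a^{1-2g}\langle1\rangle_g$. By part (3) of the same proposition, this is the part of degree $2g-2$ of $-\partial_j\Upsilon(a)$.

So $\partial_j(F+\Upsilon)$ is holomorphic at $c^0$ for all $j\in I$. The integration constant is a function of $t_M$, and it is holomorphic because $F$ is holomorphic off $\cD$. \qed

\subsection{Uniqueness}

\begin{lemma}\label{lem:liouville}
Let $f$ be holomorphic at large radius. Assume that $f$ continues along every path in $\cB\setminus\cD$, and that each branch is holomorphic at the generic points of $\cD$. Assume also that, for fixed $t_M$, $f$ tends to zero uniformly on the tori $|c_j|=e^{\rho_jT}$ as $T\to+\infty$. Then $f=0$.
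\end{lemma}

\begin{proof}
The space $\cB$ is simply connected, so $\pi_1(\cB\setminus\cD)$ is generated by small loops around generic points of $\cD$. Hence $f$ is single-valued. By Hartogs' theorem it is entire. For large $T$ the tori lie in the large radius region, since $-\sum\rho_jD_j$ is ample. Now apply the maximum principle to the polydiscs $|c_j|\le e^{\rho_jT}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mirror}(3)]
Suppose that two such series agree in genera less than $g$, and let $f$ be their difference in genus $g$. A move changes $F_g$ by an expression in the lower genera, so it does not change $f$. By (1) and (2), Lemma~\ref{lem:liouville} applies, and $f=0$. In particular, the potentials for two different values of $u$ coincide.
\end{proof}

\section{Blowup equations}\label{sec:blowup}

\subsection{A spin structure}
The form $\Omega'=e^{\theta_1+\theta_2}\Omega$ has no zeros on a smooth curve $\Sigma_c$. For a simple closed curve $\gamma$, let $\operatorname{wind}(\gamma)$ be the winding number of $\Omega'(\dot\gamma)$ around $0$. By~\cite{Joh}, the sign $\spin(\gamma)=(-1)^{\operatorname{wind}(\gamma)+1}$ extends to a function on $H_1(\Sigma_c,\Z)$ with
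\[
\spin(\gamma+\gamma')=(-1)^{\gamma\cdot\gamma'}\spin(\gamma)\spin(\gamma').
\]
This function is locally constant in $c$.

\begin{lemma}\label{lem:spin}
Every vanishing cycle $\gamma$ has $\spin(\gamma)=-1$. In the large radius frame, $\spin(B_j)=-1$ and $\spin(A_m)=(-1)^{m_1m_2}$.
\end{lemma}

\begin{proof}
Along a vanishing cycle, $\Omega'$ is close to a multiple of $d\xi_1/\xi_1$. Along a real oval it is real. In both cases the winding number is zero.

On the neck of an edge $[m,m']$, the form $\Omega'$ is close to an invariant form times $e^{((1,1)-m)\cdot\theta}$. So the winding number is $\pm\det(v,(1,1)-m)$, where $v=m'-m$. Since $v$ is primitive, $1+v_1+v_2\equiv v_1v_2$ modulo $2$. Therefore
\[
\operatorname{wind}+1\equiv v_1v_2+\det(m',m)\equiv m_1m_2+m_1'm_2'\pmod 2 .
\]
The necks are disjoint, so we may sum this along a path from $0$ to $m$.
\end{proof}

\subsection{Behavior under the moves}
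In an arbitrary frame, define $\hat Z_r$ by~\eqref{eq:Zhat} with
\[
n_m=r_m\ \ (m\in M),\qquad e^{2\pi\ii n_j}=\spin(A_j),\qquad \sgn(n+\delta_j)=\spin(B_j)\sgn(n),
\]
where $\delta_j$ is the $j$-th unit vector. This determines $\hat Z_r$ up to a constant factor. By Lemma~\ref{lem:spin}, it agrees with the previous definition at large radius. Note also that $e^{2\pi\ii r_m}=\spin(A_m)$ for $m\in M$.

For any function $P$ of $t$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\frac{P(t+\e_1n)}{\hbar^{(1)}}+\frac{P(t+\e_2n)}{\hbar^{(2)}}=\frac{P(t)}\hbar-\frac12P''(n,n)+\frac{\e_3}6P'''(n,n,n)+\dotsb .
\end{equation}
So the $n$-th term of $\hat Z_r/Z$ is $e^{-\frac12\cF''(n,n)}$ times a series in non-negative degrees, with coefficients polynomial in $n$. Since $\operatorname{Re}\partial_i\partial_j\cF$ is positive definite, the sum over $n$ converges in each degree.

\begin{lemma}\label{lem:moves}
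Under each move, $\hat Z_r$ transforms in the same way as $Z$, up to a nonzero constant factor.
\end{lemma}

\begin{proof}
Move (a) reindexes the sum by $n_I'=Ln_I+L'r$. The conditions on $n$ and $\sgn$ are preserved, because $\spin$ is multiplicative on isotropic sublattices.

By~\eqref{eq:taylor}, move (b) multiplies the $n$-th term by the same factor as $Z$, times
\[
\exp\bigl(-\pi\ii(n_I\cdot En_I+2n_I\cdot E'r)\bigr).
\]
Under $n\to n+\delta_j$, this extra factor is multiplied by $(-1)^{E_{jj}}\spin\bigl(\sum_iE_{ji}A_i+\sum_mE'_{jm}A_m\bigr)$. This equals $\spin(B_j')/\spin(B_j)$, as required.

For move (c), write $Z'^{(1)}(t'+\e_1n')\,Z'^{(2)}(t'+\e_2n')$ as a double integral. Take $t+\e_1n$ and $t+\e_2n$ as its two integration variables. By~\eqref{eq:taylor}, the product becomes a constant times
\[
\int e^{-2\pi\ii\,t_I\cdot t'_I/\hbar}\int e^{2\pi\ii\,n_I\cdot n'_I}\,Z^{(1)}(t+\e_1n)\,Z^{(2)}(t+\e_2n)\,dn_I\,dt_I .
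\]
The constant is a number, because $\hbar^{(1)}\hbar^{(2)}=-\hbar(\e_1-\e_2)^2$. In each degree, the inner integral is the Fourier transform of a convergent Gaussian times a polynomial. Poisson summation applies to it. It exchanges the roles of $\spin(A_j)$ and $\spin(B_j)$, as move (c) does.
\end{proof}

\begin{lemma}\label{lem:conifold}
In a conifold frame, every homogeneous part of $\hat Z_r/Z$ is holomorphic at the generic points of $\cD$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:spin}, the component $l=n_1$ lies in $\frac12+\Z$. For integers $L\ge0$ we have
\begin{equation}\label{eq:geom}
\frac{X_1^L}{(1-X_1)(1-X_2/X_1)}+\frac{X_2^L}{(1-X_1/X_2)(1-X_2)}-\frac1{(1-X_1)(1-X_2)}=-\sum_{\substack{i,i'\ge0\\ i+i'<L}}X_1^iX_2^{i'} .
\end{equation}
Apply this with $X_i=e^{\pm\e_i\partial_a}$ and $L=|l|-\frac12$, where $\pm$ is the sign of $l$. We obtain
\[
e^{\Upsilon(a)-\Upsilon^{(1)}(a+\e_1l)-\Upsilon^{(2)}(a+\e_2l)}=\prod_{i+i'<|l|-\frac12}\Bigl(a\pm(i+\tfrac12)\e_1\pm(i'+\tfrac12)\e_2\Bigr).
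\]
This is a polynomial of degree $(l^2-\frac14)/2$ in $a$. By Theorem~\ref{th:mirror}(2), each term of $\hat Z_r/Z$ is therefore holomorphic at $c^0$.

The sum converges normally near $c^0$ in each degree. In the direction $n_1$ this is ensured by the power of $a$. In the other directions it follows from Riemann's relations for the normalization of the nodal curve.
\end{proof}

\subsection{Proof of Theorem~\ref{th:blowup}}
By~\eqref{eq:taylor}, and since
\[
\bigl(\e_3^2/\hbar\bigr)^{(1)}+\bigl(\e_3^2/\hbar\bigr)^{(2)}-\e_3^2/\hbar=-1,
\]
the contribution of $F^{\cl}$ to the $n$-th term of $\hat Z_r/Z$ depends on $t_I$ only through the factor $\exp\sum_jf_j(n)t_j$. In particular, $\kappa_r$ is independent of $t_I$.

The function $\sum_j\rho_jf_j(n)$ has a negative definite quadratic part. By the hypothesis, every homogeneous part of $\hat Z_r/Z-\kappa_r$ thus tends to zero on the tori of Lemma~\ref{lem:liouville}.

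Suppose that $\hat Z_r/Z-\kappa_r\ne0$, and let $f$ be its nonzero homogeneous part of lowest degree. It continues along every path in $\cB\setminus\cD$, by Proposition~\ref{prop:good}. The moves are linear and commute with multiplication by $\kappa_r$. They send $(f+\dotsb)Z$ to $(f+\dotsb)Z'$, where the dots denote terms of higher degree. By Lemma~\ref{lem:moves}, in any other frame $f$ is again the lowest part of $\hat Z'_r/Z'-\kappa_r$, provided that $\hat Z'_r$ is suitably normalized.

Take this frame to be a conifold frame. Lemma~\ref{lem:conifold} shows that every branch of $f$ is holomorphic at the generic points of $\cD$. By Lemma~\ref{lem:liouville} we have $f=0$, a contradiction. \qed

\section{Examples}\label{sec:examples}

\subsection{Local \texorpdfstring{$\bP^2$}{P2}}
Take the triangle with vertices $(0,0)$, $(2,1)$, $(1,2)$. Theorem~\ref{th:mirror} shows that the refined Gromov--Witten invariants of local $\bP^2$ are given in all genera by the direct integration method of~\cite{KW,HK}.

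The degree $d$ of $\mathbf n$ on a line is a half-integer, and $f(n)=\frac18-\frac{d^2}2$. The sum~\eqref{eq:Zhat} runs over a class of $d$ modulo $3$, and all three classes satisfy the hypothesis of Theorem~\ref{th:blowup}. We get $\kappa_r\ne0$ for $d\equiv\pm\frac12$ and $\hat Z_r=0$ for $d\equiv\frac32$. These are the two unity equations and the vanishing equation conjectured in~\cite{GG,HSW}.

\subsection{The threefolds \texorpdfstring{$X_N$}{XN}}
We now prove Theorem~\ref{th:nekrasov}. Let $\alpha$ run over the roots of $\mathfrak{sl}_N$. For a positive root, $(\ba,\alpha)=a_i-a_j$ with $i<j$.

The divisors $D_1,\dots,D_{N-1}$ are Hirzebruch surfaces. On the fiber of $D_j$, the class $\bt$ has degree $a_{j+1}-a_j$. The diagonal of $\Delta$ consists of $N$ edges. On the curve of the $i$-th edge, $\bt$ has degree
\[
\log\fq-\sum_{j<i}(a_j-a_i)-\sum_{j>i}(a_i-a_j).
\]
These formulas show that we can take $\rho_j=j(N-j)$. They also show that the right hand side of~\eqref{eq:nekrasov} is a series in the $Q^\beta$ with $\beta\neq0$ effective.

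Denote by $F^{\rm N}$ the sum of $F^{\cl}$ and the right hand side of~\eqref{eq:nekrasov}. The number $\frac12\int_{D_j}\bt^2$ is half the product of the degree on the fiber and the sum of the degrees on the two toric sections. Integrating this, and using $\chi_j=4$ and $K_j^2=8$, we get, up to a function of $t_M$,
\begin{gather}
F^{\rm N}=-\frac{(\log\fq+\pi\ii N)(\ba,\ba)}{2\hbar}+\sum_{\alpha>0}\phi\bigl((\ba,\alpha)\bigr)+\log Z^{\inst},\\
\phi(w)=\frac{w^3}{6\hbar}+\frac{\e_3^2+\hbar}{12\hbar}\,w-\sum_{d\ge1}\frac{e^{d\e_3/2}+e^{-d\e_3/2}}{d\,\varsigma(d\e_1)\varsigma(d\e_2)}\,e^{-dw}.\notag
\end{gather}

The shift $t\to t+\e n$ sends $\ba$ to $\ba+\e k$ and $\fq$ to $e^{\e\nu}\fq$. Here $\nu\in\frac N2+\Z$ is fixed by $r$, and $k$ runs over a coset of the root lattice in the weight lattice. All pairs of such a number $\nu$ and such a coset occur. Let $\varpi^{1},\dots,\varpi^{N-1}$ be the fundamental weights. We use the pairs represented by
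\begin{equation}\label{eq:list}
(k_0,\nu)=(0,\nu)\ \text{ with }|\nu|\le N/2,\qquad (k_0,\nu)=\pm(\varpi^l,N/2)\ \text{ with }1\le l<N .
\end{equation}

\begin{lemma}\label{lem:list}
The pairs~\eqref{eq:list} satisfy the hypothesis of Theorem~\ref{th:blowup}. For each of them, $f(n)=0$ exactly when $k=k_0$.
\end{lemma}

\begin{proof}
Put $t_M=0$. Equation~\eqref{eq:taylor} and the identity $\sum_{\alpha>0}(k,\alpha)(\ba,\alpha)=N(k,\ba)$ give
\[
\sum_jf_j(n)t_j=\sum_{\alpha>0}\Bigl(\frac\nu N(k,\alpha)-\frac12(k,\alpha)^2\Bigr)(\ba,\alpha).
\]
For $t_j=\rho_j$, the numbers $(\ba,\alpha)$ are positive. Each bracket is non-positive. It vanishes only if $(k,\alpha)=0$, or if $(k,\alpha)=\pm1$ and $\nu=\pm N/2$ with the same sign. In the given coset, all brackets vanish exactly for $k=k_0$.
\end{proof}

For an integer $l$, put
\[
\ell_l(w)=\prod_{\substack{i,i'\ge0\\i+i'<-l}}\varsigma(w-i\e_1-i'\e_2)\prod_{\substack{i,i'\ge0\\i+i'<l-1}}\varsigma\bigl(w+(i+1)\e_1+(i'+1)\e_2\bigr).
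\]

\begin{theorem}[{\cite[Theorem~2.4]{NY}, with $d=\nu+N/2$}]\label{th:NY}
For each pair in~\eqref{eq:list}, the sum over the coset of $k_0$
\[
\sum_k\frac{\fq^{(k,k)/2}\,e^{\nu((k,\ba)-\e_3(k,k)/2)}}{\prod_\alpha\ell_{(k,\alpha)}((\ba,\alpha))}\;Z^{\inst,(1)}(\ba+\e_1k,e^{\nu\e_1}\fq)\;Z^{\inst,(2)}(\ba+\e_2k,e^{\nu\e_2}\fq)
\]
equals $Z^{\inst}(\ba,\fq)$ times a function of $\fq,\e_1,\e_2$.
\end{theorem}

\begin{lemma}\label{lem:nek}
For each pair in~\eqref{eq:list}, the series $e^{F^{\rm N}}$ satisfies the equation of Theorem~\ref{th:blowup}, with the same $\kappa_r$.
\end{lemma}

\begin{proof}
We claim that, for every integer $l$,
\begin{equation}\label{eq:phi}
\exp\bigl(\phi^{(1)}(w+\e_1l)+\phi^{(2)}(w+\e_2l)-\phi(w)\bigr)=\frac{(-1)^{l(l+1)/2}}{\ell_l(w)\,\ell_{-l}(-w)} .
\end{equation}
Both sides are invariant under $(\e_1,\e_2,l)\to(-\e_1,-\e_2,-l)$, and the case $l=0$ follows from~\eqref{eq:geom} and~\eqref{eq:taylor}. So let $l>0$. Apply~\eqref{eq:geom} with $X_i=e^{-d\e_i}$, for $L=l$ and for $L=l-1$. It shows that the series in $\phi$ contributes $\prod(1-e^{-w'})^{-1}$. Here $w'$ runs over the $l^2$ numbers
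\[
w+i\e_1+i'\e_2\quad(i+i'<l),\qquad w+(i+1)\e_1+(i'+1)\e_2\quad(i+i'<l-1).
\]
The polynomial part of $\phi$ contributes the exponential of $-\frac12l^2w+\frac16\e_3(l^3-l)$, and this exponent equals $-\frac12\sum w'$. The product of the two contributions is $\prod\varsigma(w')^{-1}$, which is~\eqref{eq:phi}.

By~\eqref{eq:taylor}, the first term of $F^{\rm N}$ contributes
\[
e^{\pi\ii N(k,k)/2}\,\fq^{(k,k)/2}\,e^{\nu((k,\ba)-\e_3(k,k)/2)} .
\]
The product of the signs in~\eqref{eq:phi} over the positive roots is $(-1)^{N(k,k)/2+\frac12\sum_{\alpha>0}(k,\alpha)}$. Also, $\sum_jn_j-\frac12\sum_{\alpha>0}(k,\alpha)$ is constant on the coset. Hence these signs cancel against $\sgn(n)\,e^{\pi\ii N(k,k)/2}$, up to a constant factor.

So, for $e^{F^{\rm N}}$, the ratio $\hat Z_r/Z$ is the sum in Theorem~\ref{th:NY} divided by $Z^{\inst}$, times a function of $t_M$. It is therefore independent of $t_I$. By Lemma~\ref{lem:list}, its leading term at large radius is $\kappa_r$, so it equals $\kappa_r$.
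\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:nekrasov}]
We follow the recursive argument of~\cite{NY}. Write $F-F^{\rm N}=\sum_\beta\delta_\beta Q^\beta$, and suppose that this is not zero. Among the classes with $\delta_\beta\ne0$, choose $\beta$ with the least value of $-\sum_j\rho_jD_j\cdot\beta$.

For each pair in~\eqref{eq:list}, both $e^F$ and $e^{F^{\rm N}}$ satisfy the blowup equation, with the same $\kappa_r\ne0$. Subtract the two equations for $\hat Z_r/Z$. By Lemma~\ref{lem:list}, the leading terms of the difference come only from $k=k_0$. They give
\begin{equation}\label{eq:linear}
e^{b\e_1}\delta_\beta^{(1)}+e^{b\e_2}\delta^{(2)}_\beta-\delta_\beta=0,\qquad b=\mathbf n\cdot\beta,
\end{equation}
where $\mathbf n$ corresponds to $(k_0,\nu)$.

The number $b$ takes at least three values. If $Q^\beta$ has degree $d>0$ in $\fq$, the pairs $(0,\nu)$ give $b=\nu d$, and there are $N+1\ge3$ values of $\nu$. If $d=0$, then $\beta$ is a combination of the fibers of the divisors $D_l$, with some coefficient $\beta_l\ne0$. The pairs $(0,\nu)$ and $\pm(\varpi^l,N/2)$ then give $b=0$ and $b=\mp\beta_l$.

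For three distinct values of $b$, the determinant of the linear system~\eqref{eq:linear} is a nonzero function of $\e_1,\e_2$. Hence $\delta_\beta=0$, a contradiction.
\end{proof}

\begin{remark}
We have identified the Gromov--Witten theory with the sheaf count only for the threefolds $X_N$. For the other threefolds of Section~\ref{sec:threefolds}, Theorem~\ref{th:mirror}(3) reduces the conjecture of~\cite{BS} to a statement about sheaves alone: their generating series should have the known genus zero part and properties (1) and (2). We do not prove that statement here.
\end{remark}

\begin{thebibliography}{ABDKS24b}

\bibitem[ABK08]{ABK} M.~Aganagic, V.~Bouchard, A.~Klemm, \emph{Topological strings and (almost) modular forms}, Comm. Math. Phys. 277 (2008).

\bibitem[ABDKS24a]{ABDKS} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{Degenerate and irregular topological recursion}, arXiv:2408.02608.

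\bibitem[ABDKS24b]{LogTR} A.~Alexandrov, B.~Bychkov, P.~Dunin-Barkowski, M.~Kazarian, S.~Shadrin, \emph{Log topological recursion through the prism of $x-y$ swap}, Int. Math. Res. Not. (2024), no.~21.

\bibitem[Bat93]{Bat} V.~Batyrev, \emph{Variations of the mixed Hodge structure of affine hypersurfaces in algebraic tori}, Duke Math. J. 69 (1993).

\bibitem[BKMP09]{BKMP} V.~Bouchard, A.~Klemm, M.~Mari\~no, S.~Pasquetti, \emph{Remodeling the B-model}, Comm. Math. Phys. 287 (2009).

\bibitem[Bri25]{Bri} A.~Brini, \emph{Conifold gap and all-genus mirror symmetry for local $\bP^2$}, preprint (2025).

\bibitem[BS24]{BS} A.~Brini, Y.~Schuler, \emph{Refined Gromov--Witten invariants}, arXiv:2410.00118.

\bibitem[CKYZ99]{CKYZ} T.-M.~Chiang, A.~Klemm, S.-T.~Yau, E.~Zaslow, \emph{Local mirror symmetry: calculations and interpretations}, Adv. Theor. Math. Phys. 3 (1999).

\bibitem[CCIT20]{CCIT} T.~Coates, A.~Corti, H.~Iritani, H.-H.~Tseng, \emph{Hodge-theoretic mirror symmetry for toric stacks}, J. Differential Geom. 114 (2020).

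\bibitem[CI18]{CI} T.~Coates, H.~Iritani, \emph{A Fock sheaf for Givental quantization}, Kyoto J. Math. 58 (2018).

\bibitem[DOSS14]{DOSS} P.~Dunin-Barkowski, N.~Orantin, S.~Shadrin, L.~Spitz, \emph{Identification of the Givental formula with the spectral curve topological recursion procedure}, Comm. Math. Phys. 328 (2014).

\bibitem[Eyn14]{Eyn} B.~Eynard, \emph{Invariants of spectral curves and intersection theory of moduli spaces of complex curves}, Commun. Number Theory Phys. 8 (2014).

\bibitem[EO15]{EO} B.~Eynard, N.~Orantin, \emph{Computation of open Gromov--Witten invariants for toric Calabi--Yau 3-folds by topological recursion, a proof of the BKMP conjecture}, Comm. Math. Phys. 337 (2015).

\bibitem[FCCZ26]{FCCZ} B.~Fang, J.~Chen, L.~Chen, Z.~Zong, \emph{Conifold gap theorem for topological recursion}, arXiv:2608.11960.

\bibitem[FLZ20]{FLZ} B.~Fang, C.-C.~M.~Liu, Z.~Zong, \emph{On the remodeling conjecture for toric Calabi--Yau 3-orbifolds}, J. Amer. Math. Soc. 33 (2020).

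\bibitem[GKZ94]{GKZ} I.~Gelfand, M.~Kapranov, A.~Zelevinsky, \emph{Discriminants, resultants, and multidimensional determinants}, Birkh\"auser, 1994.

\bibitem[Giv98]{Giv98} A.~Givental, \emph{A mirror theorem for toric complete intersections}, Progr. Math. 160, Birkh\"auser, 1998.

\bibitem[Giv01]{Giv01} A.~Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).

\bibitem[GG19]{GG} A.~Grassi, J.~Gu, \emph{BPS relations from spectral problems and blowup equations}, Lett. Math. Phys. 109 (2019).

\bibitem[HKR08]{HKR} B.~Haghighat, A.~Klemm, M.~Rauch, \emph{Integrability of the holomorphic anomaly equations}, J. High Energy Phys. (2008), no.~10.

\bibitem[Hoc24]{Hock} A.~Hock, \emph{$x-y$ duality in topological recursion for exponential variables via quantum dilogarithm}, SciPost Phys. 17 (2024).

\bibitem[HK12]{HK} M.-x.~Huang, A.~Klemm, \emph{Direct integration for general $\Omega$ backgrounds}, Adv. Theor. Math. Phys. 16 (2012).

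\bibitem[HSW18]{HSW} M.-x.~Huang, K.~Sun, X.~Wang, \emph{Blowup equations for refined topological strings}, J. High Energy Phys. (2018), no.~10.

\bibitem[Huh13]{Huh} J.~Huh, \emph{The maximum likelihood degree of a very affine variety}, Compos. Math. 149 (2013).

\bibitem[IKV09]{IKV} A.~Iqbal, C.~Koz\c{c}az, C.~Vafa, \emph{The refined topological vertex}, J. High Energy Phys. (2009), no.~10.

\bibitem[Joh80]{Joh} D.~Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. 22 (1980).

\bibitem[KW11]{KW} D.~Krefl, J.~Walcher, \emph{Extended holomorphic anomaly in gauge theory}, Lett. Math. Phys. 95 (2011).

\bibitem[LLZ06]{LLZ} J.~Li, K.~Liu, J.~Zhou, \emph{Topological string partition functions as equivariant indices}, Asian J. Math. 10 (2006).

\bibitem[NY05]{NY} H.~Nakajima, K.~Yoshioka, \emph{Instanton counting on blowup. II. $K$-theoretic partition function}, Transform. Groups 10 (2005).

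\bibitem[Nek03]{Nek} N.~Nekrasov, \emph{Seiberg--Witten prepotential from instanton counting}, Adv. Theor. Math. Phys. 7 (2003).

\bibitem[NO16]{NO} N.~Nekrasov, A.~Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. 3 (2016).

\bibitem[Osu23]{Osu} K.~Osuga, \emph{Refined topological recursion revisited: properties and conjectures}, arXiv:2305.02494.

\bibitem[Sun21]{Sun} K.~Sun, \emph{Blowup equations and holomorphic anomaly equations}, preprint (2021).

\bibitem[Tak08]{Tak} M.~Taki, \emph{Refined topological vertex and instanton counting}, J. High Energy Phys. (2008), no.~3.

\end{thebibliography}

\end{document}
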